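\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IB}{\mathbb{B}}
\newcommand{\IM}{\mathbb{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\Alg}{\mathrm{C}^*}
\newcommand{\Roe}{\mathrm{C}^*_{\mathrm{u}}}
\newcommand{\red}{\mathrm{C}^*_{\mathrm{red}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\inpro}[1]{\langle#1\rangle}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
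\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\title[C*-exactness and property A]{$\mathrm{C}^*$-exactness and property A for \'etale groupoids and locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a $\Alg$-algebra generated by weighted partial translations is exact precisely when the underlying coarse space has property A, and deduce that an \'etale groupoid is $\Alg$-exact precisely when it is strongly amenable at infinity. This extends Nishikawa's theorem on group actions and answers a question of Anantharaman-Delaroche. The \'etale assumption cannot be dropped: we construct a non-exact locally compact group whose reduced $\Alg$-algebra is exact, which settles a problem going back to Kirchberg and Wassermann.
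\end{abstract}
\maketitle

\section{Introduction}
Yu's \emph{property A} \cite{Yu00} can be read off from operator algebras. For a uniformly locally finite (\emph{ulf}) coarse space it is equivalent to nuclearity of the uniform Roe algebra \cite{STY02,Sak13}, and also to its exactness \cite{Sak20}. For a discrete group it is equivalent to exactness of the reduced $\Alg$-algebra \cite{Oza00}. Nishikawa \cite{Nis24} found a common generalization: a set of partial translations, for instance a group of permutations, generates an exact $\Alg$-algebra if and only if it generates a coarse structure with property A. Recent work has examined weaker conditions on $\red(\Ga)$. Local embeddability into $\Alg(\mathbb F_\infty)$ still forces property A \cite{Roy26}. Local reflexivity does so for certain wreath products \cite{DD26}, but not in general \cite{ZD26}.

Beyond discrete actions, the counterpart of property A is \emph{amenability at infinity}, and two cases of the equivalence are listed as open in \cite{AD26}. The first is that of \'etale groupoids. It was known for inner amenable ones \cite{AD26}, but not every \'etale groupoid is inner amenable \cite{BK26}. The second is that of locally compact groups. Here amenability at infinity is the same as exactness in the sense of Kirchberg and Wassermann \cite{KW99a,BCL17}, and it implies that $\red(G)$ is exact. The converse was known for inner amenable groups \cite{AD02} and when $\red(G)$ has a tracial state \cite{Man21}; see \cite{Fu26} for a recent approach.

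We settle both cases. The terminology is recalled in Section~\ref{sec:pre}.

\begin{thmA}[Main Theorem]\label{thm:A}
Let $\cT$ be a set of weighted partial translations on a set $X$. Then $\Alg(\cT)\subset\IB(\ell_2X)$ is exact if and only if the coarse space $\abs{\cT}$ has property A.

Moreover, for a second countable locally compact Hausdorff \'etale groupoid $\cG$ and a twist $\Sigma$ over $\cG$, the following are equivalent.
\begin{enumerate}
\item $\red(\cG,\Sigma)$ is exact.
\item The coarse space $\abs{\cG}$ formed by the source fibres has property A.
\item $\cG$ is strongly amenable at infinity.
\end{enumerate}
\end{thmA}

The case of weights in $\{0,1\}$ is the main theorem of \cite{Nis24}, and it already yields (1)$\Leftrightarrow$(2) for untwisted ample groupoids. Our proof does not rely on it.

\begin{corA}\label{cor:B}
For $\cG$ as above, the six notions of exactness in \cite{AD26} coincide: strong amenability at infinity, amenability at infinity, nuclearity of $\Roe(\cG)$, exactness of $\Roe(\cG)$, Kirchberg--Wassermann exactness, and exactness of $\red(\cG)$.
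\end{corA}

One would like $\Alg$-exactness to imply amenability at infinity for every locally compact groupoid with a Haar system. This is false already for groups, and most of the paper is devoted to the counterexample.

\begin{thmA}\label{thm:C}
There is a second countable, compactly generated, unimodular, totally disconnected locally compact group $G$ such that $\red(G)$ is exact and $G$ is not exact.

More precisely, $G=N\rtimes\Ga$ with $\Ga$ a finitely generated non-exact discrete group, and $G$ acts transitively, with compact open stabilizers, on a connected ulf graph without property A.
\end{thmA}

In particular, $\Alg$-exactness passes neither to closed subgroups nor to quotients by open normal subgroups. The basic mechanism can be seen on a tree.

\begin{ex}[Regular tree]\label{ex:tree}
Let $T$ be the $(q+1)$-regular tree and let $z\in\IB(\ell_2T)$ commute with $\mathrm{Aut}(T)$. The vector $z\delta_y$ is constant on spheres around $y$, so $\abs{z(x,y)}\le q^{-d(x,y)/2}\norm{z\delta_y}$. If $R\subset T$ is a subtree of degree $D$ and $q\geq4D^2$, the Schur test shows that the compression of $z$ to $\ell_2R$ has norm at most $2\norm{z\delta_y}$. Thus one column controls $z$ on all of $R$, also when $z$ has operator coefficients.

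Our graph contains $D$-regular finite subgraphs of large girth, which destroy property A. The stabilizers are so large that the same estimate holds on these subgraphs, so they do not obstruct exactness of $\red(G)$. It remains to arrange that nothing else does.
\end{ex}

The construction borrows several ideas. It starts from Osajda's small cancellation labellings \cite{Osa20}, and passes to finite covers of the relators in order to obtain walls, as in \cite{AO14,Osa20}. Finite groups without short cycles of cosets, which we need in Lemma~\ref{lem:Phi}, go back to Januszkiewicz and \'Swi\k{a}tkowski \cite{JS03} and to Otto \cite{Ott18}; we give a direct construction. The proof of exactness combines property A relative to a family of subsets \cite{DG07}, subexponential dimension growth \cite{Oza12}, and the spectral radius trick of \cite{CHH88}.

\section{Preliminaries}\label{sec:pre}
\subsection{Definitions}
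We write $\otimes$ for the spatial tensor product and $\odot$ for the algebraic one. Inner products are linear in the second variable.

An operator $t\in\IB(\ell_2X)$ is a \emph{weighted partial translation} if its matrix has at most one nonzero entry in each row and each column. For a set $\cT$ of such operators, $\abs{\cT}$ denotes $X$ with the coarse structure generated by the sets
\[E_{t,\delta}:=\{(x,y):\abs{t(x,y)}\geq\delta\}\qquad(t\in\cT,\ \delta>0).\]
These are graphs of partial bijections, so $\abs{\cT}$ is ulf.

Let $\cG$ be as in Theorem~\ref{thm:A}, with source fibres $\cG_u=s^{-1}(u)$. Put $\cG*\cG:=\{(\gamma,\gamma'):s(\gamma)=s(\gamma')\}$, and for compact $C\subset\cG$ put
\[E_C:=\{(\gamma,\gamma')\in\cG*\cG:\gamma\gamma'^{-1}\in C\}.\]
The entourages of $\abs{\cG}$ are the sets contained in the union of the diagonal and some $E_C$. A kernel on $\cG*\cG$ is positive definite if it is so on every $\cG_u\times\cG_u$.

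\begin{thm}[{\cite[Sections 6 and 9]{AD26}}]\label{thm:AD}
The groupoid $\cG$ is strongly amenable at infinity if and only if for every compact $C\subset\cG$ and $\ve>0$ there is a bounded continuous positive definite kernel $k$ on $\cG*\cG$ which is supported in some $E_{C'}$ and satisfies $\abs{1-k}\le\ve$ on $E_C$. Among the six conditions in Corollary~\ref{cor:B}, the first implies all the others and each implies the last.
\end{thm}

\subsection{Property A}
We use the following form of the definition \cite{Tu01,Sak13}.
\begin{defn}
A ulf coarse space has \emph{property A} if for every entourage $E$ and $\ve>0$ there is a positive definite kernel $k$, equal to $1$ on the diagonal, which is supported in an entourage and satisfies $\abs{1-k}\le\ve$ on $E$.
\end{defn}
For a graph it suffices to take for $E$ the set of edges. A coarse structure has property A as soon as all its finitely generated substructures do.

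\begin{lem}\label{lem:density}
Let $X$ be a ulf graph. Suppose that for every $\ve>0$ there are $n$ and positive operators $(\rho_x)_{x\in X}$ on a Hilbert space, of trace $1$ and rank at most $n$, such that $\sum_x\rho_x\le n1$ and $\norm{\rho_x-\rho_y}_1\le\ve$ for all edges $\{x,y\}$. Then $X$ has property A.
\end{lem}
\begin{proof}
The kernel $k(x,y):=\Tr(\rho_x^{1/2}\rho_y^{1/2})\in[0,1]$ is positive definite and equals $1$ on the diagonal. By the Powers--St{\o}rmer inequality, $k\geq1-\ve/2$ on edges. The rank bound gives $k(x,y)^2\le n\Tr(\rho_x\rho_y)$, hence $\sum_yk(x,y)^2\le n^2$.

So the matrix $T:=(k(x,y)^3)_{x,y}$ is a bounded positive operator. Deleting the entries with $k(x,y)<\delta$ changes it by at most $\delta n^2$ in norm and leaves at most $n^2/\delta^2$ entries in each row. By polynomial approximation, $T^{1/2}$ is a norm limit of real symmetric matrices with boundedly many nonzero entries in each row. Normalizing the columns of a good approximant, we obtain $m$ and real unit vectors $\eta_x\in\ell_2X$ such that $\inpro{\eta_x,\eta_y}\geq1-2\ve$ on edges and each set $X_z:=\{x:\eta_x(z)\neq0\}$ has at most $m$ points.

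Let $k'(x,y)$ be the sum of $\eta_x(z)\eta_y(z)$ over those $z$ for which $x$ and $y$ lie in one component of the subgraph induced on $X_z$. This kernel is positive definite, equals $\inpro{\eta_x,\eta_y}$ on the diagonal and on edges, and vanishes when $d(x,y)\geq m$.
\end{proof}

\section{Proof of Main Theorem}
\subsection{Weighted partial translations}
If $\abs{\cT}$ has property A, then $\Alg(\cT)$ is exact, being contained in the nuclear algebra $\Roe\abs{\cT}$.

Conversely, suppose that $A:=\Alg(\cT,1)$ is exact. Fix a finite set $\cT_0\subset\cT$ and $\delta>0$. We apply Lemma~\ref{lem:density} to the graph whose edges come from the sets $E_{t,\delta}$, $t\in\cT_0$.

The inclusion $A\subset\IB(\ell_2X)$ is nuclear \cite[Theorem 3.9.1]{BO08}. So it is a point-norm limit of maps $\beta\alpha$, where $\alpha\colon A\to\IM_n$ and $\beta\colon\IM_n\to\IB(\ell_2X)$ are unital completely positive. Write $\beta(b)=W^*(b\otimes1)W$ with an isometry $W\colon\ell_2X\to\IC^n\otimes\cK$. For $a\in A$ the Schwarz inequality gives
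\[\abs{(\alpha(a)\otimes1)W-Wa}^2\le\beta\alpha(a^*a)-\beta\alpha(a)^*a-a^*\beta\alpha(a)+a^*a.\]
Hence, given $\ve>0$, we can arrange that $\norm{(\alpha(a)\otimes1)W-Wa}\le\ve\delta/2$ for all $a\in\cT_0\cup\cT_0^*$.

Define density operators $\rho_x$ on $\cK$ by $\Tr(\rho_xb)=\inpro{W\delta_x,(1\otimes b)W\delta_x}$. They have rank at most $n$. For $\eta\in\cK$ and the standard basis $(e_j)$ of $\IC^n$,
\[\sum_x\inpro{\eta,\rho_x\eta}=\sum_{j=1}^n\norm{W^*(e_j\otimes\eta)}^2\le n\norm{\eta}^2.\]
Let $t\in\cT_0$ and $c:=t(x,y)$ with $\abs{c}\geq\delta$. Then $t\delta_y=c\delta_x$ and $t^*\delta_x=\bar c\delta_y$. For a contraction $b\in\IB(\cK)$, both
\[\bar c\Tr(\rho_xb)=\inpro{Wt\delta_y,(1\otimes b)W\delta_x}\quad\text{and}\quad\bar c\Tr(\rho_yb)=\inpro{W\delta_y,(1\otimes b)Wt^*\delta_x}\]
are within $\ve\delta/2$ of $\inpro{W\delta_y,(\alpha(t)^*\otimes b)W\delta_x}$. Thus $\norm{\rho_x-\rho_y}_1\le\ve$, and Lemma~\ref{lem:density} applies. This proves the first part of Theorem~\ref{thm:A}.

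\subsection{Groupoids}
Choose a unit vector in each fibre of the line bundle associated with $\Sigma$. The regular representations then realize $\red(\cG,\Sigma)$ on $\bigoplus_u\ell_2\cG_u=\ell_2\cG$. It is generated by the sections $f$ with compact support in an open bisection. Such an $f$ acts as a weighted partial translation whose $(\gamma,\gamma')$-entry has modulus $\abs{f(\gamma\gamma'^{-1})}$. These operators generate the coarse structure $\abs{\cG}$, so (1)$\Leftrightarrow$(2) for every twist. In view of Theorem~\ref{thm:AD}, the next lemma completes the proofs of Theorem~\ref{thm:A} and Corollary~\ref{cor:B}.

\begin{lem}
If $\abs{\cG}$ has property A, then $\cG$ is strongly amenable at infinity.
\end{lem}
\begin{proof}
Let $C=C^{-1}$ be compact and $\ve>0$. Take a kernel $k_0$ for $(E_C,\ve)$ from property A, and multiply it by $1_{r(C)}(r(\gamma))1_{r(C)}(r(\gamma'))$, so that it is supported in some $E_{C_0}$. Fix a compact neighbourhood $C'$ of $C_0$. Call a kernel $k$ on a subset of $\cG*\cG$ \emph{good} if it is continuous, positive definite, bounded by $1$, zero outside $E_{C'}$, and $\ve$-close to $1$ on $E_C$.

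We first find a good kernel $k_L$ on $L*L$ for each compact $L\subset\cG$. Given $u\in s(L)$, write $L\cap\cG_u=\{\gamma_1,\dots,\gamma_p\}$. Choose disjoint open sets $W_l\ni\gamma_l$ so small that $W_lW_m^{-1}$ misses $C$ if $\gamma_l\gamma_m^{-1}\notin C$, and lies in $C'$ if $\gamma_l\gamma_m^{-1}\in C_0$. By compactness, $L\cap s^{-1}(V)\subset\bigcup_lW_l$ for some open $V\ni u$. The kernel equal to $k_0(\gamma_l,\gamma_m)$ on $W_l\times W_m$ is good on the part of $L*L$ above $V$. We obtain $k_L$ by averaging such kernels with a partition of unity on $s(L)$.

Next exhaust $\cG$ by compact sets $L_n$ such that $L_n\cup CL_n$ lies in the interior of $L_{n+1}$. Take continuous $\chi_n\colon\cG\to[0,1]$ equal to $0$ on $L_n$ and to $1$ outside $L_{n+1}$. The function $\ell:=\sum_n\chi_n$ is continuous and proper, and $\abs{\ell(\gamma)-\ell(\gamma')}\le2$ on $E_C$. Let $\psi(t):=\cos(\pi t/2)$ on $[-1,1]$ and $\psi(t):=0$ elsewhere, and put $\psi_n:=\psi(\ell/M-n)$ for $n\geq0$. Then $\sum_n\psi_n^2=1$, and for large $M$ we have $\sum_n\psi_n(\gamma)\psi_n(\gamma')\geq1-\ve$ on $E_C$. The locally finite sum
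\[k(\gamma,\gamma'):=\sum_n\psi_n(\gamma)\psi_n(\gamma')k_{\supp\psi_n}(\gamma,\gamma')\]
is a good kernel on $\cG*\cG$, with $2\ve$ in place of $\ve$. Now apply Theorem~\ref{thm:AD}.
\end{proof}

\section{Proof of Theorem~\ref{thm:C}}
Two combinatorial ingredients, Lemma~\ref{lem:Phi} and Proposition~\ref{prop:cellsGamma}, are proved in the Appendix.

\subsection{The discrete group}
\begin{lem}\label{lem:Phi}
To every set $E$ one can attach, naturally with respect to bijections, a locally finite group $\Phi(E)$ generated by elements $t_e$ $(e\in E)$ of order two, with the following properties.
\begin{enumerate}
\item For $A\subset E$, the subgroup generated by $\{t_e:e\in A\}$ is $\Phi(A)$. Deleting the other generators defines a homomorphism $\Phi(E)\to\Phi(A)$.
\item Call a left coset of $\Phi^e:=\Phi(E\setminus\{e\})$ a \emph{letter of type $e$}. If each of the letters $i,i'$ meets each of the letters $j,j'$, then $i$ meets $i'$ or $j$ meets $j'$.
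\end{enumerate}
\end{lem}

A graph whose edges are oriented and labelled by a set $S$ defines the group with generators $S$ in which the labels of closed paths are trivial. A \emph{piece} is a path whose label is read along two paths not related by a label-preserving automorphism. The condition $Gr'(\lambda)$ requires that reduced paths have reduced labels, and that a piece lying on a simple closed path $\gamma$ has length less than $\lambda\abs{\gamma}$. For $\lambda\le1/6$ it has two consequences \cite[Lemmas 2.4 and 2.15]{GS18}. Every label-preserving map of a component into the Cayley graph is an isometric embedding with convex image. Every closed path in the Cayley graph bounds a van Kampen diagram whose faces are labelled by simple closed paths of the graph and whose interior arcs are pieces.

Fix $D\geq3$ and finite connected $D$-regular simple graphs $\Theta_n$ of girth $g_n\to\infty$ and diameter $O(g_n)$, for instance those of \cite{LPS88}. Put
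\[h_n:=\max_{j\le n}\ \abs{V(\Theta_j)}\cdot\abs{\Phi(E(\Theta_j))}.\]
Passing to a subsequence, we assume that $1<\lfloor g_n/100\rfloor<\lfloor g_{n+1}/100\rfloor$ and $g_{n+1}/h_n\to\infty$. By \cite[Theorem 2.7]{Osa20}, $\Theta:=\bigsqcup_n\Theta_n$ has a labelling by a finite set $S$ in which reduced paths have reduced labels and
\begin{equation}\label{eq:sc}
\parbox{0.84\textwidth}{the label of a reduced path of length at least $g_n/100$ in $\Theta_n$ is read along no other path in $\Theta$.}
\end{equation}
Let $\bar\Ga$ be the group defined by $\Theta$. Let $E:=\bar\Ga\times S$ be the set of edges of $\Cay(\bar\Ga)$, and put $\Phi:=\Phi(E)$. The group $\bar\Ga$ acts on $E$ and hence on $\Phi$. Consider the homomorphism
\[\theta\colon\mathbb F_S\to\Phi\rtimes\bar\Ga,\qquad s\mapsto(t_{(1,s)},s).\]
It sends a word $x$ to $(\phi(x),\bar x)$, where $\phi(x)=t_{e_1}\cdots t_{e_l}$ records the edges of the path in $\Cay(\bar\Ga)$ that starts at $1$ and reads $x$.

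Since $\Theta_n$ embeds in $\Cay(\bar\Ga)$, recording edges gives a homomorphism $\pi_1(\Theta_n)\to\Phi(E(\Theta_n))$. Let $\widehat\Theta_n$ be the normal cover of $\Theta_n$ corresponding to its kernel, with the lifted labelling. It has at most $h_n$ vertices. Let $\Ga$ be the group defined by $\bigsqcup_n\widehat\Theta_n$. By construction $\theta$ factors through $\Ga$. We put $\Lambda:=\ker(\Ga\to\bar\Ga)$.

By \eqref{eq:sc}, a reduced path of length at least $g_j/100$ in $\widehat\Theta_j$ is determined by its label up to a deck transformation. Hence $\bigsqcup_n\widehat\Theta_n$ satisfies $Gr'(1/100)$. A copy of $\widehat\Theta_j$ in $\Cay(\Ga)$ is a \emph{relator of index $j$}, and $\cR$ is the set of all relators. A relator $R$ of index $j$ has the following properties.
\begin{itemize}
\item[(R1)] It is isometrically embedded and convex.
\item[(R2)] It shares no reduced path of length at least $g_j/100$ with another relator.
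\item[(R3)] A geodesic of length less than $g_j$ in $R$ projects to a simple path in $\Cay(\bar\Ga)$.
\end{itemize}
The last holds because $R$ covers an embedded copy of $\Theta_j$. A sequence of finite $D$-regular graphs whose girth tends to infinity does not have property A \cite{Wil11}. So $\Ga$ does not have property A, by (R1). Nevertheless, the relators are the only obstruction, in the following sense.

\begin{prop}\label{prop:cellsGamma}
For every $\ve>0$ there are arbitrarily large $k$ and maps $\kappa\colon\Ga\to\Ga\sqcup\cR$ such that $\dist(x,\kappa(x))\le9k$ for all $x$, and $\kappa$ takes at most $e^{\ve k}$ values on each ball of radius $k$.
\end{prop}

\subsection{The locally compact group}
The group $\Ga$ acts on letters through $\theta$. Put $J:=\{\Phi^e:e\in E\}$ and
\[J_x:=xJ=\{\phi(x)\Phi^e:e\in E\}\qquad(x\in\Ga).\]
Make $\cI:=\bigcup_xJ_x$ a graph by calling two letters \emph{adjacent} if they are distinct and meet. Each $J_x$ is a clique with one letter of each type. If $x,x'$ are joined by an edge of $\Cay(\Ga)$ lying over $e\in E$, then $J_x$ and $J_{x'}$ differ exactly in the letter of type $e$. In particular, every letter of $\cI$ is adjacent to all but finitely many letters of $J$.

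Fix $q\geq4D^2$. Let $N_0$ be the graph product over $\cI$ of groups $F_i\cong\IZ/q\IZ$, that is, their free product modulo the relations $[F_i,F_j]=1$ for adjacent $i,j$. Every finite subset of $\cI$ lies in a finite set $I$ whose members are all adjacent to all members of $J\setminus I$: it suffices to add finitely many letters of $J$. For such $I$ put
\[N(I):=N_I\times\prod_{i\in J\setminus I}F_i,\]
where $N_I\subset N_0$ is the discrete group generated by the $F_i$ with $i\in I$. These locally compact groups form a directed system of open inclusions. Their union $N$ contains $N_0$ as a dense subgroup and $K:=\prod_{i\in J}F_i$ as a compact open subgroup. Each $N_I$ is an iterated amalgamated free product of finite groups, hence exact \cite{Dyk04}. Therefore $\red(N)=\varinjlim\red(N(I))$ is exact.

Since every $J_x\triangle J$ is finite, the action of $\Ga$ on $N_0$ extends to $N$. We define
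\[G:=N\rtimes\Ga,\qquad K_x:=xKx^{-1}=\prod_{i\in J_x}F_i.\]
The group $G$ is second countable, totally disconnected, and generated by $K\cup S$. It is unimodular, because $K\cap K_s$ has index $q$ in both $K$ and $K_s$ for $s\in S$. It is not exact, because exactness passes to closed subgroups \cite{KW99b} and $\Ga$ is not exact.

Let $X$ be the graph with vertex set $G/K$ and edges $\{gK,gsK\}$, where $g\in G$ and $s\in S$. It is connected and ulf, and $G$ acts transitively on it. There are graph morphisms $X\to\Cay(\Ga)\to\Cay(\bar\Ga)$, and the first has the section $x\mapsto xK$. Thus $\Ga$ embeds isometrically in $X$, and $X$ does not have property A. We identify subsets of $X$ with right $K$-invariant subsets of $G$.

It remains to show that $\red(G)$ is exact.

\subsection{A partition of the graph}
We need the normal form theorem for graph products \cite{Gre90}. A \emph{syllable} is a nontrivial element of some $F_i$, and $i$ is its letter. Any two shortest words in syllables representing $w\in N_0$ differ by swaps of consecutive syllables with adjacent letters. Order the positions in such a word by the relation generated by ``$l$ precedes $l'$ and their letters are not adjacent''. The lower sets of this order correspond bijectively to the prefixes of $w$.

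Represent each position by the prefix corresponding to the lower set it generates. This gives a finite poset $H(w)\subset N_0$, which determines $w$. For $u\in H(w)$ the lower set generated by $u$ is $H(u)$. Hence the order, and the letter and type of $u$, do not depend on $w$. Moreover:
\begin{itemize}
\item[(H1)] incomparable elements of $H(w)$ have adjacent letters;
\item[(H2)] if $u'$ covers $u$, their letters are disjoint.
\end{itemize}

Every vertex of $X$ has the form $v=wxK$ with $w\in N_0$ and $x\in\Ga$. Let $H(v)$ be obtained from $H(w)$ by deleting the maximal elements whose letter lies in $J_x$. By (H2), no maximal element of $H(v)$ has its letter in $J_x$. It is the poset of the unique shortest element of $w(N_0\cap K_x)$, so it depends only on $v$.

Since $N_0$ is dense in $N$, two neighbours in $X$ can be written as $v=wxK$ and $v'=wx'K$ with the same $w\in N_0$. Therefore:
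\begin{itemize}
\item[(H3)] $H(v)\setminus H(v')$ has at most one element. Its letter lies in $J_{x'}\setminus J_x$, so its type is the edge of $\Cay(\bar\Ga)$ below $\{v,v'\}$.
\end{itemize}
For $u\in N_0$ define the \emph{cost}
\[c_v(u):=\dist\bigl(v,\{v'\in X:u\notin H(v')\}\bigr).\]
It is finite because $H(K)=\emptyset$, it is $1$-Lipschitz in $v$, and it is positive exactly when $u\in H(v)$. If $u\le u'$, then $c_v(u)\geq c_v(u')$.

\begin{lem}\label{lem:thin}
For $v\in X$ and an integer $M\geq1$, the set $\{u\in H(v):c_v(u)\le M\}$ involves fewer than $2M$ types and has at most $2M^2$ elements.
\end{lem}
\begin{proof}
For each $u$ in this set choose a path $p_u$ of length at most $M$ from $v$ to a vertex $v'$ with $u\notin H(v')$. Let $E_u\subset E$ be the set of edges below $p_u$. Every $u'\in H(v)$ with $u'\geq u$ is lost at some step of $p_u$. By (H3), there are at most $M$ such $u'$ and their types lie in $E_u$. Elements of one type form a chain by (H1), so our set has at most $M$ elements of each type.

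Let $u_1,u_2$ be in our set, with types $e\neq f$. We claim that $f\in E_{u_1}$ or $e\in E_{u_2}$. Suppose not. Let $x\in\Ga$ be the image of $v$, and let $j_e,j_f\in J_x$ be the letters of types $e,f$. The letter $j_f$ belongs to $J_y$ for every $y$ below $p_{u_1}$. So by (H3) it meets the letter of every $u'\geq u_1$ in $H(v)$. Likewise $j_e$ meets the letter of every $u'\geq u_2$ in $H(v)$.

Some $u_1'\geq u_1$ in $H(v)$ has a letter $i_1$ disjoint from $j_e$. Indeed, if the letter of $u_1$ is not $j_e$, take $u_1'=u_1$. Otherwise $u_1$ is not maximal in $H(v)$, and by (H2) any element covering it will do. Similarly, some $u_2'\geq u_2$ has a letter $i_2$ disjoint from $j_f$. By the previous paragraph, $u_1'\not\geq u_2$ and $u_2'\not\geq u_1$. So $u_1'$ and $u_2'$ are incomparable, and $i_1$ meets $i_2$ by (H1). Now each of $i_1,j_e$ meets each of $i_2,j_f$, while $i_1\cap j_e=i_2\cap j_f=\emptyset$. This contradicts Lemma~\ref{lem:Phi}(2) and proves the claim.

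Suppose that $n$ types occur, and pick one $u$ of each type. Each $E_u$ contains at most $M-1$ types other than that of $u$. So the claim gives $n(n-1)/2\le n(M-1)$, that is, $n<2M$.
\end{proof}

\begin{prop}\label{prop:cellsX}
For every integer $k\geq1$ there is a partition of $X$ such that each ball of radius $k$ meets at most $8k$ parts, and each part lies in the $4k^3$-neighbourhood of a left translate of $N\Lambda$ or of $\Ga K$.
\end{prop}
\begin{proof}
We take the fibres of the following map $\kappa\colon X\to E\sqcup N_0$. If some $u$ has $k<c_v(u)\le3k$, let $\kappa(v)$ be the type of one such $u$. Otherwise let $\kappa(v)$ be the element $w\in N_0$ for which $H(w)$ is the lower set
\[\{u:c_v(u)>k\}=\{u:c_v(u)>3k\}.\]

Consider the ball of radius $k$ around $v_0$. In the first case $1\le c_{v_0}(u)\le4k$, so fewer than $8k$ values occur by Lemma~\ref{lem:thin}. If two vertices $v,v'$ of the ball are in the second case, then $c_v(u)>3k$ implies $c_{v'}(u)>k$, and vice versa. So $\kappa(v)=\kappa(v')$.

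If $\kappa(v)=e\in E$, then by (H3) a path of length at most $3k$ from $v$ passes over $e$. So $v$ is within $3k$ of the preimage of the initial vertex of $e$, which is a coset of $N\Lambda$.

If $\kappa(v)=w\in N_0$, then $v=wa_1\cdots a_pxK$, where the syllables $a_l$ correspond to the elements of $H(v)$ of cost at most $k$. By Lemma~\ref{lem:thin}, $p\le2k^2$. By (H3), each $a_l$ lies in some $K_y$ with $d(x,y)\le k$. It fixes $yK$, so it moves $xK$ by at most $2k$. Hence $d(v,wxK)\le4k^3$.
\end{proof}

\subsection{Notations}
Realize $\red(G)$ on $L^2(G)$ by the right regular representation $\rho$. Let $\cA\subset\red(G)$ be the dense $*$-subalgebra of locally constant, compactly supported functions. Its elements commute with left translations and have finite propagation with respect to $L^2(G)=\bigoplus_{gK\in X}L^2(gK)$. Each of them satisfies $z=p_Uzp_U$, where $p_U$ is the average of $\rho$ over a subgroup $U=\prod_{i\in J'}F_i$ with $J'\subset J$ cofinite. For a Borel set $\Omega\subset G$, let $P_\Omega$ be the projection onto $L^2(\Omega)$.

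Fix a concrete unital $\Alg$-algebra $B$, a closed ideal $B_0$, and an approximate unit $(b_\alpha)$ of $B_0$. For $z\in\cA\odot B$, let $\abs{z}$ be the norm of its image in $\red(G)\otimes(B/B_0)$, and put $z_\alpha:=z(1\otimes(1-b_\alpha))$. For a family $\cF$ of subsets of $X$ put
\[\norm{z}_\cF:=\lim_\alpha\sup_{\Omega\in\cF}\norm{z_\alpha P_\Omega},\qquad[z]_\cF:=\lim_\alpha\sup_{\Omega\in\cF}\norm{P_\Omega z_\alpha P_\Omega}.\]
If $P:=\bigoplus_\Omega P_\Omega$ acts on $\mathcal H:=\bigoplus_\Omega L^2(G)$, these are the norms of $zP$ and $PzP$ in $(\IB(\mathcal H)\otimes B)/(\IB(\mathcal H)\otimes B_0)$. In a $\Alg$-algebra, $\norm{PyP}^m\le\norm{Py^mP}$ for a projection $P$ and $y\geq0$, by Jensen's inequality. Hence
\begin{equation}\label{eq:power}
\norm{z}_\cF^{2m}\le[(z^*z)^m]_\cF\le\norm{(z^*z)^m}_\cF.
\end{equation}

\begin{defn}
The family $\cF$ is \emph{tame} if $\norm{z}_\cF\le\abs{z}$ for all $z\in\cA\odot B$. A subset $Y\subset X$ is tame if $\{Y\}$ is.
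\end{defn}
Now $\norm{z}_{\{X\}}$ is the norm of $z$ in $(\red(G)\otimes B)/(\red(G)\otimes B_0)$. Since $B$ and $B_0$ are arbitrary, exactness of $\red(G)$ will follow once $X$ is shown to be tame.

\begin{lem}\label{lem:tame}\leavevmode
\begin{enumerate}
\item If for each $U$ there is $c_U$ such that $[z]_\cF\le c_U\abs{z}$ whenever $z=p_Uzp_U$, then $\cF$ is tame.
\item A finite union of tame families is tame. If $\cF$ is tame and $r,l$ are fixed, then the subsets of the $r$-neighbourhoods of unions of $l$ left translates of members of $\cF$ form a tame family.
\item Let $Y\subset X$. Suppose that for every $\ve>0$ there are arbitrarily large $k$ and partitions of $Y$ into a tame family, such that each ball of radius $k$ in $X$ meets at most $e^{\ve k}$ parts. Then $Y$ is tame.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By \eqref{eq:power}, $\norm{z}_\cF^{2m}\le c_U\abs{z}^{2m}$ for all $m$.

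(2) The first assertion is clear. There are $g_1,\dots,g_n\in G$ such that the $r$-neighbourhood of any $\Omega\subset X$ is $\bigcup_j\Omega g_j$. For $g\in G$ we have $\norm{z_\alpha P_{g\Omega g_j}}=\norm{z_\alpha\rho(g_j)^{-1}P_\Omega}$. The element $z\rho(g_j)^{-1}$ lies in $\cA\odot B$, and $\abs{z\rho(g_j)^{-1}}=\abs{z}$. So the new family $\cF'$ satisfies $\norm{z}_{\cF'}\le ln\abs{z}$, and (1) applies.

(3) Let $z$ have propagation at most $r\geq1$, and let $\cF$ be a partition as in the statement. Put $m:=\lfloor k/2r\rfloor$ and $y:=(z^*z)^m$. The range of $y_\alpha P_\Omega$ is supported in the $k$-neighbourhood of $\Omega$, and each vertex lies in at most $e^{\ve k}$ of these neighbourhoods. By Cauchy--Schwarz, $\norm{y_\alpha P_Y}\le e^{\ve k/2}\sup_{\Omega\in\cF}\norm{y_\alpha P_\Omega}$. So \eqref{eq:power} gives $\norm{z}_{\{Y\}}^{2m}\le e^{\ve k/2}\abs{z}^{2m}$. Letting $k\to\infty$ yields $\norm{z}_{\{Y\}}\le e^{\ve r/2}\abs{z}$, and $\ve$ is arbitrary.
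\end{proof}

\subsection{Proof}
The compression $z\mapsto P_NzP_N$ is a complete contraction from $\red(G)$ to the exact algebra $\red(N)$. Hence $[z]_{\{N\}}\le\abs{z}$. By Lemma~\ref{lem:tame}, $N$ is tame, and so is its subset $K$. The next lemma is the estimate of Example~\ref{ex:tree}.

\begin{lem}\label{lem:relators}
The family $\{RK:R\in\cR\}$ is tame.
\end{lem}
\begin{proof}
Let $z=p_Uzp_U$ have propagation at most $r$, where $U=\prod_{i\in J'}F_i$, and put $b:=\abs{J\setminus J'}$. The relators of index $j$ with $g_j\le r$ have bounded size, so they give a tame family by Lemma~\ref{lem:tame}(2).

Let $R$ have index $j$ with $g_j>r$, and let $x,y\in R$ with $l:=d(x,y)\le r$. By (R1) and (R3), $\phi(x)^{-1}\phi(y)=t_{e_1}\cdots t_{e_l}$ with distinct $e_1,\dots,e_l$. By Lemma~\ref{lem:Phi}(1), this element lies in none of the groups $\Phi^{e_m}$. So $\abs{J_y\setminus J_x}\geq l$, and the finite group
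\[L:=\prod_{i\in yJ'\setminus J_x}F_i\]
has order at least $q^{l-b}$. It satisfies $L\subset yUy^{-1}$ and $L\cap K_x=\{1\}$.

Let $\xi$ be a vector supported in $yK$. As $K$ is abelian, $p_U\xi$ is invariant under left translation by $yUy^{-1}$. So $z_\alpha\xi=z_\alpha p_U\xi$ is invariant under $L$. The cosets $gxK$ with $g\in L$ are distinct, and $z_\alpha\xi$ has the same norm on each. Hence
\[\norm{P_{xK}z_\alpha P_{yK}}\le q^{(b-l)/2}\norm{z_\alpha P_{yK}}=q^{(b-l)/2}\norm{z_\alpha P_K}.\]
At most $D^l$ points of $R$ lie at distance $l$ from a given one, so the Schur test gives
\[\norm{P_{RK}z_\alpha P_{RK}}\le q^{b/2}\sum_{l\geq0}D^lq^{-l/2}\norm{z_\alpha P_K}\le2q^{b/2}\norm{z_\alpha P_K}.\]
Since $K$ is tame, Lemma~\ref{lem:tame}(1) applies with $c_U=2q^{b/2}$.
\end{proof}

\begin{lem}\label{lem:two}
The sets $\Ga K$ and $N\Lambda$ are tame.
\end{lem}
\begin{proof}
We use Lemma~\ref{lem:tame}(3). Take $k$ and $\kappa$ from Proposition~\ref{prop:cellsGamma}, and partition both sets by the fibres of the composite of $\kappa$ with $X\to\Ga$. Each ball of radius $k$ meets at most $e^{\ve k}$ parts. It remains to see that the two partitions are tame.

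Each part of $\Ga K$ lies in the $9k$-neighbourhood of a translate of $K$ or of a set $RK$ with $R\in\cR$. So this partition is tame by Lemmas~\ref{lem:tame}(2) and~\ref{lem:relators}.

For $N\Lambda$, let $\cF$ be the family of sets $NZ$, where $Z$ is a fibre of the map $R\to\bar\Ga$ for some relator $R$. If $R$ has index $j$, then $Z$ is $g_j$-separated by (R1) and (R3). Let $z$ have propagation at most $r$. If $g_j>r$, then $P_{NZ}z_\alpha P_{NZ}$ is a direct sum of copies of $P_Nz_\alpha P_N$. The remaining sets $NZ$ are unions of boundedly many cosets of $N$, so they form a tame family. Thus $[z]_\cF\le\abs{z}$, and $\cF$ is tame.

Each part of $N\Lambda$ lies in the $9k$-neighbourhood of a coset of $N$ or of a set $N\{y\in R:d(1,\bar y)\le9k\}$. The latter is a union of at most $(2\abs{S}+1)^{9k}$ members of $\cF$. So Lemma~\ref{lem:tame}(2) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
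By Lemmas~\ref{lem:two} and~\ref{lem:tame}(2), the partitions in Proposition~\ref{prop:cellsX} are tame. Since $8k$ grows subexponentially, $X$ is tame by Lemma~\ref{lem:tame}(3). Hence $\red(G)$ is exact. The other assertions were verified in the construction.
\end{proof}

\section{Appendix}
\subsection{Proof of Lemma~\ref{lem:Phi}}
It suffices to treat finite sets; the general case follows by taking direct limits. We proceed by induction, starting from $\Phi(\emptyset):=1$ and $\Phi(\{e\}):=\IZ/2\IZ$. Let $\abs{E}\geq2$, and write $\Phi^{ef}:=\Phi(E\setminus\{e,f\})$, and so on. Note that (1) implies $\Phi(A)\cap\Phi(A')=\Phi(A\cap A')$ inside any group already constructed.

For each ordered pair $e\neq f$, define involutions acting on the right of $\Omega_{ef}:=\Phi^e\times\Phi^f$ by
\begin{gather*}
(a,b)t_h:=(at_h,bt_h)\quad(h\neq e,f),\qquad(a,b)t_f:=(at_f,b),\\
(a,b)t_e:=\begin{cases}(a,bt_e)&\text{if }a\in\Phi^{ef},\\(a,b)&\text{otherwise.}\end{cases}
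\end{gather*}
Let $\Phi(E)$ be the group of permutations of $\bigsqcup_{e\neq f}\Omega_{ef}$ that they generate.

\emph{Property (1).} The first coordinate of $\Omega_{ef}$ shows that deleting $t_e$ defines a homomorphism $\Phi(E)\to\Phi^e$. So it suffices to check that a word $w$ without $t_h$ which is trivial in $\Phi^h$ acts trivially on each $\Omega_{ef}$. By induction, $w$ remains trivial after deleting all occurrences of some generators. In particular $w$ fixes first coordinates. We follow the second coordinate of $(a,b)$.

If $h=e$, it is multiplied by $w$ with $t_f$ deleted. If $h=f$, the condition $a\in\Phi^{ef}$ does not change while $w$ is applied, so $b$ is multiplied by $w$ or by $w$ with $t_e$ deleted. Now let $h\neq e,f$. If $a\Phi^{eh}$ misses $\Phi^{ef}$, then $b$ is multiplied by $w$ with $t_e$ and $t_f$ deleted. In all these cases $b$ is fixed. In the remaining case pick $a_0\in a\Phi^{eh}\cap\Phi^{ef}$. The map
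\[\Phi^{eh}\times\Phi^{fh}\to\Omega_{ef},\qquad(a',b')\mapsto(a_0a',bb')\]
has $(a,b)$ in its image. It intertwines the actions of the generators other than $t_h$, because $a_0a'\in\Phi^{ef}$ if and only if $a'\in\Phi^{efh}$. Its domain is one of the sets used to define $\Phi^h$, so $w$ acts trivially there.

\emph{Property (2).} Suppose that $i\cap i'=j\cap j'=\emptyset$. After a translation, $i=\Phi^e$ and $j=\Phi^f$. Here $e\neq f$, since $i'$ meets $j$ but not $i$. Write $i'=u\Phi^g$ with $u\in\Phi^f$, and $j'=v\Phi^h$ with $v\in\Phi^e$. Since $i'$ meets $j'$, we have $uu'=vv'$ for some $u'\in\Phi^g$ and $v'\in\Phi^h$. Spell $u,u',v,v'$ without $t_f,t_g,t_e,t_h$ respectively, and apply both sides to $(1,1)\in\Omega_{ef}$.

While $u$ is applied, the first coordinate stays in $\Phi^{ef}$, so the second becomes $u$. After $u'$ the second coordinate lies in $u\Phi^g=i'$. On the other hand, after $v$ the first coordinate is $v$ and the second lies in $\Phi^e$. While $v'$ is applied, the first coordinate stays in $j'$, which misses $\Phi^f$. So $t_e$ does not act, and the second coordinate stays in $\Phi^e=i$. This contradicts $i\cap i'=\emptyset$.\qed

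\subsection{Proof of Proposition~\ref{prop:cellsGamma}}
We begin with a standard curvature count, in the spirit of Strebel's classification of triangles.

\begin{lem}\label{lem:triangle}
Consider a simple geodesic triangle in $\Cay(\Ga)$, filled by a diagram whose interior arcs are pieces. If a face has perimeter $P$, then at most $0.09P$ of its edges are interior, and at most $P/2$ lie on any one side.
\end{lem}
\begin{proof}
Two points of the face are at distance at most $P/2$, which gives the second assertion. For the first we may assume that there are at least two faces. Let $\mathsf e(\Pi)$ and $\mathsf i(\Pi)$ be the numbers of maximal exterior and interior arcs of a face $\Pi$. Euler's formula gives $\sum_\Pi(6-2\mathsf e(\Pi)-\mathsf i(\Pi))\geq6$; see \cite[Lemma 2.14]{GS18}.

If $\mathsf e(\Pi)\geq2$, then $\mathsf i(\Pi)\geq2$ and the term of $\Pi$ is at most $0$. If $\mathsf e(\Pi)=0$, or if $\Pi$ has a single exterior arc and it lies in one side, then $\mathsf i(\Pi)>50$ and the term is negative. Every other face has a corner of the triangle inside its exterior arc. There are at most three such faces, each with term at most $3$. So every term is at least $-3$, whence $\mathsf i(\Pi)\le9$.
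\end{proof}

Take $n$ large and put $k:=\lfloor g_{n+1}/100\rfloor$, so that $k>h_n$. For each $x\neq1$ in $\Ga$ choose a neighbour closer to $1$. Iterating gives geodesics $\gamma_x$ from $x$ to $1$ which form a tree. Let $p(x)$ be the vertex of $\gamma_x$ whose distance to $1$ is
\[\tau(x):=\max\bigl\{0,\ 3k\lfloor d(1,x)/3k\rfloor-6k\bigr\}.\]
Then $d(x,p(x))<9k$, and $d(x,p(x))\geq6k$ unless $\tau(x)=0$. If $\gamma_{p(x)}$ begins with a segment of length at least $g_j/10$ in a relator $R$ of index $j>n$, put $\kappa(x):=R$. This $R$ is unique by (R2). Otherwise put $\kappa(x):=p(x)$. In both cases $\kappa(x)$ depends only on $p(x)$ and is within $9k$ of $x$.

\smallskip
\emph{Claim.} If $d(x,x')\le2k$, $\tau(x)=\tau(x')$ and $d(p(x),p(x'))>2h_n$, then $\kappa(x)=\kappa(x')$.
\smallskip

Write $p:=p(x)$, $p':=p(x')$ and $\tau:=\tau(x)$, which is positive. A geodesic from $x$ to $x'$ stays at distance at least $\tau+4k$ from $1$, while $\gamma_x$ and $\gamma_{x'}$ merge only after $p$ and $p'$. So there is a simple geodesic triangle with sides $\gamma\subset\gamma_x$, $\gamma'\subset\gamma_{x'}$ and $\sigma$, such that $p\in\gamma$, $p'\in\gamma'$, and $\sigma$ has length at most $2k$ and distance at least $4k$ from $p$ and $p'$. Fill it as in Lemma~\ref{lem:triangle}. Let $\Pi$ be the face containing the edge of $\gamma$ that follows $p$, and define $\Pi'$ likewise from $\gamma'$ and $p'$.

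Suppose that $\Pi$ comes from a relator of index at most $n$. Then it has at most $h_n$ vertices, so it misses $\sigma$. By Lemma~\ref{lem:triangle} it contains a vertex $y\in\gamma'$. Now $d(p,y)\le h_n$ and $d(y,p')=\abs{d(1,y)-\tau}\le h_n$, contradicting $d(p,p')>2h_n$.

So $\Pi$ lies in a relator $R$ of index $j>n$, and its perimeter satisfies $P\geq g_j\geq100k$. At most $0.02P$ of its edges lie on $\sigma$. By Lemma~\ref{lem:triangle}, at least $0.39P$ lie on each of $\gamma$ and $\gamma'$. Hence at least $0.3P$ lie on $\gamma$ after $p$, and at least $0.3P$ lie on $\gamma'$ after $p'$. The same applies to $\Pi'$.

If $\Pi\neq\Pi'$, then following $\gamma$ from $p$ and returning along $\gamma'$ to $p'$, we meet edges of $\Pi,\Pi',\Pi,\Pi'$ in this order. This is impossible in a disc. So $\Pi=\Pi'$, and $R$ contains $p$ and $p'$. By convexity, both $\gamma_p$ and $\gamma_{p'}$ begin with a segment of length at least $0.3g_j$ in $R$. Thus $\kappa(x)=R=\kappa(x')$, which proves the claim.

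On a ball of radius $k$ the function $\tau$ takes at most two values. By the claim, $\kappa$ takes at most $2+2(2\abs{S}+1)^{2h_n}$ values there. Since $h_n/k\to0$, this is at most $e^{\ve k}$ for all large $n$.\qed

\end{document}
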